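# Secondary terms in the distribution of saddle connection directions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every ergodic $SL(2,\mathbb R)$-invariant measure on a stratum and almost every translation surface, we expand the number of saddle connections of length at most $R$ in a sector in powers of $R$. The error is $O(R^{1+\epsilon})$, uniformly over all sectors. In rank at least two, and so for the generic surface of every genus $g\ge2$, the expansion has infinitely many non-zero terms $R^{s_j}$ with $1<s_j<2$. This determines the true order of the error in the quadratic counting law. As an application, on every surface whose orbit closure has rank at least two, the number of directions in a wide wedge has superlinear variance and a non-Gaussian limit law.

## 1. Introduction

### 1.1. Generalized diagonals

A generalized diagonal in a rational polygon is a billiard path from one corner to another. Masur [Ma2] proved that the number of those of length at most $R$ has order $R^2$. Athreya and Chaika [AC] studied how their directions are spaced at the scale $R^{-2}$ of the mean gap. We consider the larger scales: *by how much does the number of directions in an arc differ from its expected value?*

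Independent random directions would give a deviation of about $R$. We show that on a generic translation surface the deviation is a larger power of $R$, and we describe it down to the level $R^{1+\epsilon}$.

### 1.2. Organization of the paper

The rest of §1 states the results and discusses earlier work. Background is in §2. In §3 we state three technical propositions and deduce Theorem 1.2 from them. They are proved in §4, §5 and §6, and §4 also contains the proof of Theorem 1.1. In §7 we prove Theorem 1.3 and apply it to billiards.

### 1.3. Translation surfaces and saddle connections

Let $\omega$ be a translation surface of genus $g\geq 2$ and area one. A *saddle connection* $\gamma$ is an oriented straight segment joining zeros of $\omega$, with no zero in its interior. It has holonomy $v_\gamma\in\mathbb C$, length $|\gamma|$ and direction $\theta_\gamma$. Distinct saddle connections are counted separately even if their holonomies agree. For an arc $I\subset S^1$ put
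$$N(\omega,R,I)=\#\{\gamma:|\gamma|\le R,\ \theta_\gamma\in I\},\qquad N(\omega,R)=N(\omega,R,S^1).$$
The length $|I|$ is normalized so that $|S^1|=1$.

Throughout, $\mu$ is an ergodic $SL(2,\mathbb R)$-invariant probability measure on a stratum. Its *rank* is defined in §2.1. The Masur–Veech measure on a component of a stratum has rank $g$.

### 1.4. Counting in sectors

**Theorem 1.1.** *There are a constant $c_\mu>0$ and exponents $2>s_1>s_2>\dots>1$, finite in number (possibly none) or tending to $1$, with the following property. For $\mu$-almost every $\omega$ there are Hölder continuous, finitely additive functions $\nu_j^\omega$ on arcs, with $\nu_j^\omega(S^1)\ne0$, such that for all $\epsilon>0$, all $R\ge1$ and all arcs $I$,*
$$\Big|N(\omega,R,I)-c_\mu|I|R^2-\sum_{s_j>1+\epsilon}\nu_j^\omega(I)R^{s_j}\Big|\le C_\epsilon(\omega)R^{1+\epsilon}.\tag{1.1}$$
*The function $C_\epsilon$ belongs to $L^2(\mu)$.*

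Let $\lambda_2$ be the second Lyapunov exponent of the Kontsevich–Zorich cocycle on the tangent space of the support of $\mu$ (§2.1).

**Theorem 1.2.** *If $\mu$ has rank at least two, there are infinitely many exponents $s_j$, and $s_1\ge2\lambda_2$.*

So in every stratum of genus $g\ge2$, for almost every $\omega$,
$$\lim_{R\to\infty}\frac{N(\omega,R)-c_\mu R^2}{R^{s_1}}\quad\text{exists and is not zero,}\qquad 1<s_1<2 .$$
Square-root cancellation fails, and it still fails after any finite number of terms has been subtracted. In the hyperelliptic components $\lambda_2\to1$ as $g\to\infty$ [EKMZ]. Hence $s_1\to2$ there, and no power saving holds uniformly in the genus. We do not compute the value of $s_1$.

### 1.5. Wide wedges

The preceding theorems concern almost every surface, so they say nothing about a given billiard table. The next one applies to individual surfaces. Following [AC], let $N_R^\theta(\omega,\sigma)$ count the saddle connections of length at most $R$ whose direction is within $\sigma/R^2$ of $\theta$. Let $X_\sigma$ be the number of saddle connections of a $\mu$-random surface with holonomy in the triangle $T(\sigma)$ with vertices $0$ and $(1,\pm\sigma)$. Its mean is $c_\mu\sigma/\pi$.

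**Theorem 1.3.** *Let $\omega$ be any surface whose orbit closure has rank at least two, and let $\mu$ be the affine measure of that orbit closure.*

*(a) Choose $\theta$ uniformly in $S^1$ and $\log R$ uniformly in $[0,L]$. As $L\to\infty$, $N_R^\theta(\omega,\sigma)$ converges in law to $X_\sigma$.*

*(b) As $\sigma\to\infty$, $\sigma^{-s_1/2}(X_\sigma-\mathbb EX_\sigma)$ converges in law, together with its second moment, to a random variable $Y$. Moreover $\mathbb E|Y|^p=\infty$ for $p>4/(2-s_1)$.*

*In particular $\operatorname{Var}X_\sigma\sim C\sigma^{s_1}$ with $C>0$, and the central limit theorem fails.*

Part (a) is a routine combination of [AC] and [EMM]. The new statement is (b).

### 1.6. Earlier work

Eskin and Masur [EMa] proved $N(\omega,R)\sim c_\mu R^2$ almost everywhere. Nevo, Rühr and Weiss [NRW] obtained an error $O(R^{2-\kappa})$, also for sectors, with $\kappa>0$ depending on the spectral gap. For lattice surfaces, Veech [Ve1] related the count to Eisenstein series. Burrin, Nevo, Rühr and Weiss [BNRW] derived explicit error terms from this, and Kelmer and Yu [KY] give almost everywhere estimates on closed orbits. Fu and Sanchez [FS] study the limiting point process of directions, and show that in the principal stratum it becomes Poisson as $g\to\infty$. Theorem 1.3 shows that in fixed genus it has long-range correlations.

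The numbers $s_j(2-s_j)/4$ are eigenvalues of the foliated Laplacian studied by Avila and Gouëzel [AG]. Theorem 1.2 is therefore incompatible with Yoccoz's conjecture that there are none below $1/4$ (see [Mag]). The existence of such eigenvalues would not by itself produce any term in (1.1), since an eigenfunction may be orthogonal to all Siegel–Veech transforms, as cusp forms are. We have to show that infinitely many are not.

Several ideas are borrowed. Continuing an Eisenstein series by the resolvent is classical [CdV]. The $\nu_j^\omega$ are analogues of the finitely additive measures of Bufetov and Forni [BF]. The induction in §6.2 adapts Beardon's proof [Be] that a cusp forces a critical exponent above $1/2$. In §6.3 we combine a version of Forni's contraction lemma [Fo] with the idea, from [AG], of playing many derivatives against recurrence. The link between these ingredients and counting is the integration by parts in §5.

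## 2. The $SL(2,\mathbb R)$-action and strata

Write $G=SL(2,\mathbb R)$, $g_t=\operatorname{diag}(e^t,e^{-t})$ and $u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix}$, and let $r_\theta$ be the rotation by $\theta$. Let $S$ be the underlying surface and $\Sigma$ the set of zeros.

### 2.1. Coordinates and measures

A *chart* is a convex open set in period coordinates $H^1(S,\Sigma;\mathbb C)$ on which some triangulation by saddle connections persists. We identify the surfaces in a chart by the maps that are affine on each triangle. Let $p$ be the projection to absolute cohomology, and let $\xi\wedge\xi'$ be the cup product of $p(\xi)$ and $p(\xi')$.

By [EMi], the support $\mathcal M$ of $\mu$ has an open, invariant, conull set of *regular* points. Near a regular point $\omega$, $\mathcal M$ is the area-one locus in $W_\omega\otimes\mathbb C$ for a subspace $W_\omega\subset H^1(S,\Sigma;\mathbb R)$, and $\mu$ has a smooth positive density. The space $p(W_\omega)$ is symplectic [AEM], and the *rank* is half its dimension. Put
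$$H^0_\omega=\{\xi\in H^1(S,\Sigma;\mathbb R):\xi\wedge\omega=0\},\qquad W^0_\omega=W_\omega\cap H^0_\omega .$$
These spaces are constant along $G$-orbits. The rank is at least two exactly when $p(W_\omega^0)\ne0$, and then $\lambda_2$ is the top Lyapunov exponent on $p(W^0_\omega)$.

We use the norm $\|\xi\|_\omega=\sup_\gamma|\xi(\gamma)|/|\gamma|$ of [AGY]. It depends continuously on $\omega$ and satisfies $\|\xi\|_{g_t\omega}\le e^{t}\|\xi\|_\omega$ for $t\geq0$. We write $\|\xi\|^{(2)}_\omega$ for the Hodge norm of $p(\xi)$, that is, the $L^2$ norm of its harmonic representative.

### 2.2. Quoted results

For a function $f$ on the plane let $\hat f(\omega)=\sum_\gamma f(v_\gamma)$. Let $\Delta$ be the Casimir operator of $G$, normalized to equal the non-negative foliated Laplacian on rotation-invariant functions. It is self-adjoint on $L^2(\mu)$. Put $q(s)=s(2-s)/4$.

**(A)** If $f$ is bounded with compact support, then $\int\hat f\,d\mu=\frac{c_\mu}{\pi}\int f$ [Ve2], and $\hat f\in L^2(\mu)$. The latter is due to [ACM] for Masur–Veech measures and to [Bo] in general. It supersedes the contrary assertion in §5 of the arXiv version of [AC].

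**(B)** The spectrum of $\Delta$ in $(0,1/4)$ consists of eigenvalues that can accumulate only at $1/4$ [AG]. By Bargmann's classification, the rest of the spectrum below $1/4$ lies in $\{q(2),q(3),\dots\}$.

**(C)** Let $\ell(\omega)$ be the length of a shortest saddle connection, let $0<\delta<1/4$, and put $V=\max(1,\ell^{-1-\delta})$. Then $N(\omega,2)\ll V(\omega)$ [EMa, Theorem 5.1]. Also, for all $\omega$ and $\tau\ge0$,
$$\int_0^1V(g_\tau u_t\omega)\,dt\le Ce^{-(1-2\delta)\tau}V(\omega)+C,$$
by [EMa] and [At], in the form given in [AG, §6].

**(D)** On every surface, cylinder directions are dense [Ma1] and almost every direction is uniquely ergodic [KMS].

## 3. Series over saddle connections

### 3.1. Eisenstein series

Fix a smooth $\psi:(0,\infty)\to[0,1]$ equal to $0$ on $(0,1/2]$ and to $1$ on $[1,\infty)$. For bounded measurable $\varphi$ on $S^1$ define the function
$$E(\varphi,s)(\omega)=\sum_\gamma\psi(|\gamma|)\,\varphi(\theta_\gamma)\,|\gamma|^{-s}.$$
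Write $e_n(\theta)=e^{in\theta}$, and let $a_n(\varphi)$ be the coefficient of $e_n$ in the Fourier series of $\varphi$.

**Proposition 3.1.** *The series $E(\varphi,s)$ converges in $L^2(\mu)$ for $\operatorname{Re}s>2$ and continues meromorphically to $\operatorname{Re}s>1$. The poles $s_0=2>s_1>s_2>\cdots$ of $E(1,s)$ are real and can accumulate only at $1$. Moreover:*

*(a) For $1<\operatorname{Re}s<3$,*
$$\|E(\varphi,s)\|_2\ll\frac{|s|\,\|\varphi\|_\infty}{(\operatorname{Re}s-1)\,|\operatorname{Im}s|}.$$
*For all but countably many $x\in(1,3)$, $\|E(\varphi,s)\|_2\ll_x\|\varphi\|_\infty$ on the line $\operatorname{Re}s=x$.*

*(b) The poles of $E(\varphi,s)$ are simple and lie among the $s_j$. The residues $\phi_j(\varphi)$ satisfy $\|\phi_j(\varphi)\|_2\ll_j\|\varphi\|_\infty$, and $\phi_0(\varphi)=2c_\mu a_0(\varphi)$.*

*(c) For $j\ge1$, $\phi_j(1)\ne0$ almost everywhere, and $\|\phi_j(e_n)\|_2\ll_j(1+|n|)^{(1-s_j)/2}$.*

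### 3.2. Biased saddle connections

Let $\mu$ have rank at least two. For a saddle connection $\gamma$ on a regular surface $\omega$, define its *bias*
$$b(\gamma)=\sup\{|\xi(\gamma)|/|\gamma|:\xi\in W^0_\omega,\ \|\xi\|_\omega\le1\}\in[0,1].$$
It is small when $\gamma$ is equidistributed on the surface. For even $k\ge2$ put
$$B_k(\omega,s)=\sum_\gamma b(\gamma)^k|\gamma|^{-s}.$$
The next proposition relates this positive series to the Eisenstein series.

**Proposition 3.2.** *There are a non-empty open set $U$ and a compact set $\mathcal K$ of regular points with the following property. For each even $k\geq2$ there is a function $Z_k(s)=\int r^{-s}\,dm_k(r)$, with $m_k$ a positive measure supported away from $0$, such that for real $s$*
$$\int_UB_k(\omega,s)\,d\mu\ll Z_k(s)\ll\int_{\mathcal K}B_k(\omega,s)\,d\mu,\tag{3.1}$$
*and for $\operatorname{Re}s>2$*
$$(s-1)s\cdots(s+k-2)\,Z_k(s)=\sum_{|n|\le k}\int F_n\,E(e_n,s)\,d\mu+(\text{an entire function}).\tag{3.2}$$
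*Here the $F_n$ are bounded functions with $\int F_n\,d\mu=0$.*

**Proposition 3.3.**

*(a) For all even $k\ge2$, all $m\geq0$ and almost every $\omega$, $\liminf_{s\downarrow1}(s-1)^mB_k(\omega,s)>0$.*

*(b) For every compact set $\mathcal K$ of regular points and every $\epsilon>0$, there is an even $k$ such that $B_k(\cdot,1+\epsilon)$ is bounded on $\mathcal K$.*

*(c) If $s<2\lambda_2$, then $\int_UB_2(\omega,s)\,d\mu=\infty$ for every non-empty open set $U$ of regular points.*

### 3.3. Proof of Theorem 1.2

Let $\alpha_k\le2$ be the abscissa of convergence of $Z_k$. Formula (3.2) continues $Z_k$ meromorphically to $\operatorname{Re}s>1$. There is no pole at $2$, by Proposition 3.1(b) and because $\int F_0\,d\mu=0$. So all poles lie among $s_1,s_2,\dots$.

Suppose that $\alpha_k\le1$. Then $Z_k$ is holomorphic in $\operatorname{Re}s>1$. For small $\epsilon$, on the circle $s=1+\epsilon+\frac\epsilon2e^{i\vartheta}$, formula (3.2) and Proposition 3.1(a) give
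$$|Z_k(s)|\ll\epsilon^{-3}|\sin\vartheta|^{-1}.$$
Since $\log|Z_k|$ is subharmonic and $\log|\sin\vartheta|$ is integrable, $Z_k(1+\epsilon)\ll\epsilon^{-3}$. On the other hand, Proposition 3.3(a), (3.1) and Fatou's lemma give $Z_k(1+\epsilon)\gg\epsilon^{-4}$. This contradiction shows that $\alpha_k>1$.

By Landau's theorem [Wi, Ch. II, §5], the abscissa of convergence of the transform of a positive measure is a singular point. Hence every $\alpha_k$ is one of $s_1,s_2,\dots$. Proposition 3.3(b) gives $\inf_k\alpha_k=1$, so there are infinitely many $s_j$. Proposition 3.3(c) gives $s_1\ge\alpha_2\ge2\lambda_2$. ∎

## 4. Spectral expansion

### 4.1. Proof of Proposition 3.1

If $t\geq 0$ and $|v|\le e^t$, then $|g_tr_\theta v|\le2$ for a set of $\theta$ of measure $\gg e^{-2t}$. So $N(\omega,e^t)\ll e^{2t}\int N(g_tr_\theta\omega,2)\,d\theta$. By (A), $\|N(\cdot,R)\|_2\ll R^2$ for $R\ge1$. This gives convergence for $\operatorname{Re}s>2$. For smooth $\varphi$, the same bound applies to all Lie derivatives, so $E(\varphi,s)$ is a smooth vector.

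On the plane, in polar coordinates, the Casimir operator is $-\frac14(r^2\partial_r^2+3r\partial_r)$. It does not involve $\theta$, and it multiplies $r^{-s}$ by $q(s)$. Put
$$f_s(r)=-\tfrac14\big(r^2\psi''+(3-2s)r\psi'\big)r^{-s}.$$
This function is entire in $s$ and supported in $1/2\le r\le1$. For smooth $\varphi$ and $2<\operatorname{Re}s<3$ we obtain
$$E(\varphi,s)=(\Delta-q(s))^{-1}\,\widehat{f_s\varphi}.\tag{4.1}$$

Both sides of (4.1) are continuous in $L^2(\mu)$ under bounded almost everywhere convergence of $\varphi$. Indeed, by rotation invariance, almost no surface has a saddle connection direction in a given null set. So (4.1) holds for all bounded $\varphi$.

By (B), the right side is meromorphic in $1<\operatorname{Re}s<3$. Its poles are simple and lie in a discrete subset of $(1,2]$ independent of $\varphi$. In this strip,
$$\|\widehat{f_s\varphi}\|_2\ll|s|\,\|\varphi\|_\infty,\qquad |\operatorname{Im}q(s)|=\tfrac12(\operatorname{Re}s-1)|\operatorname{Im}s|.$$
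Part (a) now follows from the spectral theorem.

Fix $s\in(1,2]$ and let $P$ be the projection onto the $q(s)$-eigenspace. The residue of $E(\varphi,\cdot)$ at $s$ is $-P\widehat{f_s\varphi}/q'(s)$. Let $h_n$ be this residue for $\varphi=e_n$. It is a smooth vector, $h_{-n}=\overline{h_n}$, and $h_n=0$ for odd $n$ because saddle connections can be reversed.

Let $X_+$ and $X_-$ be the elements of $\mathfrak{sl}_2(\mathbb C)$ that act on the plane as $v\partial_{\bar v}$ and $\bar v\partial_v$. Then $X_+^*=-X_-$ and
$$X_\pm(e_nr^{-s})=-\tfrac12(s\pm n)\,e_{n\pm2}\,r^{-s}.$$
Derivatives of $\psi$ contribute only entire functions of $s$, so $X_\pm h_n=-\frac12(s\pm n)h_{n\pm2}$. Evaluating $\langle X_+h_n,h_{n+2}\rangle$ in two ways gives
$$\|h_{n+2}\|_2^2=\frac{n+2-s}{n+s}\,\|h_n\|_2^2\qquad(n\ge0).\tag{4.2}$$
This proves the estimate in (c).

If $h_0=0$, then all $h_n$ vanish. Approximating $\varphi$ by its Fejér means shows that no $E(\varphi,\cdot)$ has a pole at $s$. If $s=2$, then (4.2) gives $h_n=0$ for $n\ne0$. Thus $h_0$ is $G$-invariant, hence constant, and it equals $2c_\mu$ by (A). This proves (b).

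Finally, along almost every orbit, $\phi_j(1)$ is an eigenfunction of the hyperbolic Laplacian and so is real-analytic. On such an orbit it is either zero or almost everywhere non-zero. By ergodicity the first case has measure zero. ∎

### 4.2. Star-shaped regions

**Lemma 4.1.** *Let $\varphi$ and $h$ be measurable functions on $S^1$ with $|\varphi|\le1$ and $1\le h\le2$, and let $0<\epsilon<1$. There is a function $M$ with $\|M\|_2\ll_\epsilon1$ such that, for almost every $\omega$ and all $R\ge1$,*
$$\Big|\sum_{|\gamma|\le Rh(\theta_\gamma)}\varphi(\theta_\gamma)-\sum_{j\geq 0,\ s_j>1+\epsilon}\frac{\phi_j(\varphi h^{s_j})(\omega)}{s_j}R^{s_j}\Big|\le M(\omega)R^{1+\epsilon}.$$

*Proof.* By linearity assume $\varphi\ge0$. Choose $\eta\in(0,\epsilon/2)$ so that Proposition 3.1(a) applies on the line $\operatorname{Re}s=1+\eta$.

For $0<\delta\le1$, let $w_\delta(x)$ equal $1$ for $x\le1$, equal $0$ for $x\ge e^\delta$, and be linear in $\log x$ in between. Its Mellin transform is
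$$\tilde w_\delta(s)=\frac{e^{\delta s}-1}{\delta s^2}.$$
For $1\le\operatorname{Re}s\le3$ we have $|\tilde w_\delta(s)|\ll\delta^{-\eta}|s|^{-1-\eta}$. Mellin inversion gives
$$N_\delta(R):=\sum_\gamma\psi(|\gamma|)\varphi(\theta_\gamma)\,w_\delta\Big(\frac{|\gamma|}{Rh(\theta_\gamma)}\Big)=\frac1{2\pi i}\int_{\operatorname{Re}s=5/2}E(\varphi h^s,s)\,\tilde w_\delta(s)R^s\,ds.$$
Move the line of integration, in $L^2(\mu)$, to $\operatorname{Re}s=1+\eta$. This gives
$$\Big|N_\delta(R)-\sum_{s_j>1+\eta}\phi_j(\varphi h^{s_j})\,\tilde w_\delta(s_j)R^{s_j}\Big|\ll M_0\,\delta^{-\eta}R^{1+\eta},$$
where
$$M_0=\int_{\operatorname{Re}s=1+\eta}|E(\varphi h^s,s)|\,|s|^{-1-\eta}\,|ds|,\qquad\|M_0\|_2\ll_\eta1.$$
The inequality holds almost everywhere for all rational $R$ and $\delta$, and hence for all $R$ and $\delta$ by continuity.

The sum in the lemma lies between $N_\delta(Re^{-\delta})$ and $N_\delta(R)+N(\omega,1)$. Take $\delta=1/R$ and use $\tilde w_\delta(s_j)=1/s_j+O(\delta)$. The terms with $s_j\le1+\epsilon$ are absorbed in $M$. ∎

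### 4.3. Proof of Theorem 1.1

Define
$$\nu_j^\omega(I)=\frac1{s_j}\sum_na_n(1_I)\,\phi_j(e_n)(\omega).$$
Then $\nu_0^\omega(I)=c_\mu|I|$. For $j\ge1$, $\nu_j^\omega(S^1)=\phi_j(1)(\omega)/s_j$ is non-zero almost everywhere.

Fix $0<\epsilon<1$ and put $\kappa=\epsilon/2$. By Proposition 3.1,
$$A=\sum_{s_j>1+\epsilon}\ \sum_n(1+|n|)^{\kappa-1}|\phi_j(e_n)|\in L^2(\mu).$$
Since $|a_n(1_I)|\ll|I|^\kappa(1+|n|)^{\kappa-1}$, the series defining these $\nu_j^\omega$ converge absolutely, and $|\nu_j^\omega(I)|\ll A(\omega)|I|^\kappa$.

Let $M_n$ be the function given by Lemma 4.1 for $\varphi=e_n$ and $h=1$. Then
$$A'=\sum_n\frac{M_n}{(1+|n|)\log^2(2+|n|)}\in L^2(\mu).$$

For each arc $I$ and integer $H\ge1$, Selberg's trigonometric polynomials $P^\pm$ of degree $H$ satisfy $P^-\le1_I\le P^+$ and $\|P^\pm-1_I\|_{L^1}\le1/(H+1)$ [Mo, Ch. 1]. Thus $|a_n(P^\pm)-a_n(1_I)|\le1/(H+1)$ and $|a_n(P^\pm)|\ll1/(1+|n|)$. Sum $P^\pm(\theta_\gamma)$ over $|\gamma|\le R$ and apply Lemma 4.1 to each Fourier mode. We get
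$$\Big|N(\omega,R,I)-\sum_{j\geq 0,\ s_j>1+\epsilon}\nu_j^\omega(I)R^{s_j}\Big|\ll A(\omega)H^{-\kappa}R^2+A'(\omega)R^{1+\epsilon}\log^2(2+H).$$
Take $H=\lceil R^{1/\kappa}\rceil$. This gives (1.1) with $2\epsilon$ in place of $\epsilon$. Letting $\epsilon\to0$ along a sequence completes the proof. ∎

## 5. Deforming along saddle connections

We would like to differentiate the Eisenstein series transversally to the $G$-orbits. The obstacle is that a deformation creates and destroys saddle connections. However, a saddle connection survives every deformation parallel to it, so we differentiate each term in its own direction.

### 5.1. Integration by parts

Let $\xi$ be a real class, and let $D\subset\mathbb C$ be an open disc such that $\omega+D\xi$ lies in a chart. For a homotopy class $\gamma$ of oriented arcs between zeros, let $D_\gamma$ be the open set of $z\in D$ for which $\gamma$ is a saddle connection of $\omega+z\xi$. On this set $|\gamma|$ and $\theta_\gamma$ are functions of $z$. Write $\partial_\theta=e^{i\theta}\partial_z+e^{-i\theta}\partial_{\bar z}$ for the derivative in the direction $e^{i\theta}$, and $dz$ for area measure.

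**Lemma 5.1.** *For $\chi\in C_c^\infty(D)$ and $k\ge1$,*
$$\int_{D_\gamma}|\gamma|^{-s}\,(\partial_\theta^k\chi)\big|_{\theta=\theta_\gamma}\,dz=(s-1)s\cdots(s+k-2)\,\xi(\gamma)^k\int_{D_\gamma}|\gamma|^{-s-k}\chi\,dz.$$

*Proof.* Let $z\in D_\gamma$, let $\theta=\theta_\gamma(z)$, and let $z'=z+te^{i\theta}\in D$ with $t$ real. The surfaces at $z$ and $z'$ have the same class $\operatorname{Im}(e^{-i\theta}\,\cdot\,)$. The piecewise affine map between them therefore preserves the corresponding one-form on each triangle. It also preserves orientation, so it preserves the oriented foliation in direction $\theta$. Hence it takes $\gamma$ to a saddle connection in direction $\theta$. So $D_\gamma$ contains the whole chord of $D$ through $z$ in direction $\theta$, and $\theta_\gamma$ is constant along that chord.

If $\xi(\gamma)=0$, then $v_\gamma$ is constant. The chords are parallel, and both sides vanish.

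Otherwise, use $v_\gamma=re^{i\theta}$ as a coordinate on $D_\gamma$. Then $dz=\xi(\gamma)^{-2}r\,dr\,d\theta$ and $\partial_\theta=\xi(\gamma)\partial_r$. The chords are radial segments, and $\chi$ has compact support in each. Integrate $r^{1-s}\partial_r^k\chi$ by parts $k$ times on each chord. ∎

### 5.2. Proof of Proposition 3.2

If $\xi\in W^0_\omega$, then $\xi\wedge\xi=\xi\wedge\omega=0$. So for small $z$ the surface $\omega+z\xi$ has area one and lies in $\mathcal M$, and $\xi\in W^0_{\omega+z\xi}$.

Near a regular point $\omega_0$, choose a smooth basis $\xi_1(\omega),\dots,\xi_d(\omega)$ of $W^0_\omega$. Put $\Psi_{i,z}(\omega)=\omega+z\xi_i(\omega)$. For small $z$ these are local diffeomorphisms of $\mathcal M$, close to the identity in $C^1$. Choose a smooth bump function $\zeta\ge0$ with small support and $\zeta(\omega_0)>0$. Then choose a non-zero $\chi\ge0$ in $C_c^\infty(D)$, where $D$ is a much smaller disc about $0$. Define
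$$Z_k(s)=\sum_i\iint\zeta(\omega)\chi(z)\sum_{\gamma\text{ on }\Psi_{i,z}(\omega)}\xi_i(\omega)(\gamma)^k\,|\gamma|^{-s-k}\,dz\,d\mu(\omega).$$
Since $k$ is even, this is the transform of a positive measure. That measure is supported away from $0$ because the surfaces involved lie in a compact set $\mathcal K$.

Change variables to $\omega'=\Psi_{i,z}(\omega)$. The Jacobians are bounded above and below. For $\omega'$ in a small neighborhood $U$ of $\omega_0$ and $z\in D$, the vectors $\xi_i(\Psi_{i,z}^{-1}\omega')$ form a basis of $W^0_{\omega'}$, uniformly close to the basis at $\omega_0$. This proves both inequalities in (3.1).

Now write $\partial_\theta^k\chi=\sum_{|n|\le k}e^{in\theta}\chi_n$. Each $\chi_n$ is a derivative of order $k$ of $\chi$, so $\int\chi_n\,dz=0$. Define $F_n$ by
$$F_n\,\mu=\sum_i\int\chi_n(z)\,(\Psi_{i,z})_*(\zeta\mu)\,dz.$$
It is bounded, is supported in $\mathcal K$, and has integral zero.

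Apply Lemma 5.1 on each disc $\omega+D\xi_i(\omega)$, sum over $\gamma$ and $i$, and integrate against $\zeta\mu$. Everything converges absolutely for $\operatorname{Re}s>2$, and we obtain
$$(s-1)s\cdots(s+k-2)Z_k(s)=\sum_n\int F_n\sum_\gamma e^{in\theta_\gamma}|\gamma|^{-s}\,d\mu.$$
Inserting the cutoff $\psi$ changes the right side by an entire function, since lengths are bounded below on $\mathcal K$. This is (3.2). ∎

## 6. Bounds for biased saddle connections

In this section $\mu$ has rank at least two. We write $\xi(C)$ for the value of a class $\xi$ on the core curve of a cylinder $C$. Let $I_0$ be the arc of directions of the vectors $(x,y)$ with $y<0$ and $0<x/y<1$.

### 6.1. Cylinders

**Lemma 6.1.** *For almost every $\omega$ and every open arc $I$, a class in $p(W_\omega)$ that vanishes on all cylinders with direction in $I$ is zero.*

*Proof.* Let $A_\omega\subset p(W_\omega)$ be the annihilator of the cylinders with direction in $I_0$. Cylinders persist under small deformations, so $A_{\omega'}\subset A_\omega$ for $\omega'$ near $\omega$. Hence the set $O$ of regular points where $\dim A_\omega$ is minimal is open, and $A_\omega$ is locally constant on $O$.

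Let $\xi\in A_\omega$, and let $\theta\in I_0$ be a uniquely ergodic direction without saddle connections. By (D), there are cylinders whose directions tend to $\theta$. Their core curves, divided by their lengths, converge in homology to the asymptotic cycle in direction $\theta$. So $\xi\wedge\operatorname{Im}(e^{-i\theta}\omega)=0$. Two such directions give $\xi\wedge\omega=0$.

If $\omega\in O$, it follows that $\xi\wedge\omega'=0$ for all nearby $\omega'\in\mathcal M$. These surfaces span $W_\omega\otimes\mathbb C$, and $p(W_\omega)$ is symplectic, so $\xi=0$. Thus $A_\omega=0$ on $O$.

For almost every $\omega$ and almost every $\theta$, ergodicity gives $g_tr_\theta\omega\in O$ for arbitrarily large $t$. The arcs $r_{-\theta}g_{-t}I_0$ shrink to a point, and for a positive measure set of $\theta$ this point lies in $I$. ∎

Next we show that twisting in a cylinder makes the Hodge norm grow linearly. Let $\mathcal I\subset L^2(S)$ be the orthogonal complement of $\{\partial_xf:f\in C_c^\infty(S\setminus\Sigma)\}$. If a class $\xi\in H^1(S;\mathbb R)$ is represented by a closed $L^2$ form $a\,dx+a^*dy$, let $\Pi\xi$ be the projection of $a$ to $\mathcal I$.

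This does not depend on the representative, since $C_c^\infty(S\setminus\Sigma)$ is dense in $W^{1,2}(S)$. The map $\Pi$ is the same for $\omega$ and $u_n\omega$, because they have the same vector field $\partial_x$ and the same area form.

Let $K(\omega)<\infty$ be the least constant such that every $f$ in the image of $\Pi$ has a preimage of Hodge norm at most $K(\omega)\|f\|_2$. It is measurable, because $\|\Pi\xi\|_2=\lim_{t\to\infty}e^{-t}\|\xi\|^{(2)}_{g_{-t}\omega}$.

**Lemma 6.2.** *Let $C$ be a horizontal cylinder on $\omega$, and let $\delta,K_0>0$. There are $\delta'>0$ and $n_0$ such that $\|\xi\|^{(2)}_{u_n\omega}\ge\delta'n$ whenever $n\ge n_0$, $K(u_n\omega)\le K_0$, $\|\xi\|^{(2)}_\omega\le1$ and $|\xi(C)|\ge\delta$.*

*Proof.* The indicator function of $C$ lies in $\mathcal I$. Pairing it with $f=\Pi\xi$ gives $\|f\|_2\ge\delta_1$ for some $\delta_1=\delta_1(C,\delta)>0$.

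Put $\epsilon=\delta_1/2K_0$. By the definition of $\mathcal I$, we can represent $\xi$ by a form $a\,dx+a^*dy$ with $\|a-f\|_2\le\epsilon$. Choosing such forms for a basis and extending linearly, we can keep $\|a\|_2$ and $\|a^*\|_2$ bounded independently of $\xi$.

Choose $\xi'$ with $\Pi\xi'=f$ and $\|\xi'\|^{(2)}_{u_n\omega}\le K_0\|f\|_2$. In the coordinates of $\omega$, its harmonic form on $u_n\omega$ is
$$a'dx+(a''+na')\,dy,\qquad\text{with }\ \|a'\|_2,\ \|a''\|_2\le K_0\|f\|_2 .$$
Since $\int fa'=\|f\|_2^2$, we get
$$\xi\wedge\xi'=n\int aa'+O(\|f\|_2)\ge n\big(\|f\|_2^2-\epsilon K_0\|f\|_2\big)-O(\|f\|_2).$$
On the other hand, $|\xi\wedge\xi'|\le K_0\|f\|_2\,\|\xi\|^{(2)}_{u_n\omega}$. Therefore $\|\xi\|^{(2)}_{u_n\omega}\ge n\delta_1/2K_0-O(1)$. ∎

For $v\ne0$, let $h_v$ be the matrix of the form $g_tr_\theta$ with $h_vv=(1,0)$.

**Lemma 6.3.** *Let $Q:\mathcal M\to[0,\infty]$ be measurable and finite on an invariant conull set. For almost every $\omega$ and every cylinder holonomy $v$ of $\omega$, there is $Q_0<\infty$ such that $\{n\in\mathbb N:Q(u_nh_v\omega)\le Q_0\}$ has positive density.*

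*Proof.* On the space of pairs $(\omega,v)$, take the measure given by $\mu$ and counting measure in $v$. It is $G$-invariant. By (A), it is finite on $\{|v|\le1\}$.

The group $G$ acts transitively on non-zero vectors and preserves Lebesgue measure, and the stabilizer of $(1,0)$ is $\{u_t\}$. So in the coordinates $(h_v\omega,v)$, our measure is the product of a finite $u_t$-invariant measure with Lebesgue measure. The function $Q$ is finite almost everywhere for the first factor. Apply Birkhoff's theorem to $u_1$ and the sets $\{Q\le Q_0\}$, $Q_0\in\mathbb N$. ∎

### 6.2. Proof of Proposition 3.3(a)

Fix $k$. For an open arc $I$ put
$$\Phi(\omega,I,s)=\inf\Big\{\sum_{\theta_\gamma\in I}\xi(\gamma)^k|\gamma|^{-s-k}\ :\ \xi\in W^0_\omega,\ \|\xi\|^{(2)}_\omega=1\Big\}.$$
The infimum is over a non-empty set, since the rank is at least two. Fixing one such $\xi$ shows that $B_k(\omega,s)\gg_\omega\Phi(\omega,I,s)$.

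Say that $\omega$ has property $(m)$ if $\liminf_{s\downarrow1}(s-1)^m\Phi(\omega,I,s)>0$ for every open arc $I$. This property is $G$-invariant, because each element of $G$ changes lengths and Hodge norms by bounded factors. We prove by induction that it holds almost everywhere for each integer $m\ge0$.

Let $\omega$ be typical and fix $I$. By Lemma 6.1, there are $\delta>0$ and finitely many cylinders $C_i$ with directions in $I$ such that each $\xi$ in the infimum satisfies $|\xi(C_i)|\ge\delta$ for some $i$. A core curve is homologous to the sum of the saddle connections on one boundary component of its cylinder. This proves property $(0)$.

Assume property $(m)$ almost everywhere. Let $Q(\omega)$ be the least positive integer $Q\ge K(\omega)$ such that
$$\Phi(\omega,I_0,s)\ge Q^{-1}(s-1)^{-m}\qquad\text{for }1<s\le1+1/Q.$$
It is finite on an invariant conull set.

It suffices to bound the sum from below, uniformly over the $\xi$ with $|\xi(C)|\ge\delta$, for each $C=C_i$. Let $v$ be the holonomy of $C$. Replacing $\omega$ by $h_v\omega$ changes only the constants, so assume $v=(1,0)$. By Lemmas 6.3 and 6.2, there is a set $\mathcal N\subset\mathbb N$ of positive density, independent of $\xi$, on which $Q(u_n\omega)\le Q_0$ and $\|\xi\|^{(2)}_{u_n\omega}\gg n$.

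The arcs $u_{-n}I_0$ are disjoint, and they lie in $I$ for large $n$. Discard the other $n$ from $\mathcal N$. The map $u_{-n}$ multiplies lengths by at most $2n$. So for $s$ close to $1$,
$$\sum_{\theta_\gamma\in I}\xi(\gamma)^k|\gamma|^{-s-k}\ge\sum_{n\in\mathcal N}(2n)^{-s-k}\big(\|\xi\|^{(2)}_{u_n\omega}\big)^k\,\Phi(u_n\omega,I_0,s)\gg(s-1)^{-m}\sum_{n\in\mathcal N}n^{-s}.$$
The last sum is $\gg(s-1)^{-1}$. This proves property $(m+1)$. ∎

### 6.3. Proof of Proposition 3.3(b)

We need a norm that detects relative classes and expands at less than the maximal rate. Let $\|\xi\|^{(4)}_\omega$ be the least $L^4$ norm of a closed form representing $\xi\in H^1(S,\Sigma;\mathbb R)$.

Local primitives of such forms are continuous, by Morrey's inequality. So relative periods are well defined, and this is a norm. The minimum is attained, by reflexivity. The norm is continuous in $\omega$, because the piecewise affine maps between nearby surfaces are nearly isometries. The map $g_t$ changes the coefficients $(a,a^*)$ of a form to $(e^{-t}a,e^ta^*)$, so $\|\xi\|^{(4)}_{g_t\omega}\le e^t\|\xi\|^{(4)}_\omega$ for $t\ge0$.

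**Lemma 6.4.** *For each compact subset $\mathcal K_1$ of the stratum there is $\eta>0$ such that $\|\xi\|^{(4)}_{g_1\omega}\le e^{1-\eta}\|\xi\|^{(4)}_\omega$ for all $\omega\in\mathcal K_1$ and $\xi\in H^0_\omega$.*

*Proof.* By compactness it suffices to exclude $\|\xi\|^{(4)}_{g_1\omega}=e\|\xi\|^{(4)}_\omega$ for $\xi\ne0$. In that case the minimizing form on $\omega$ must be $a^*dy$. Closedness gives $\partial_xa^*=0$. The Euler–Lagrange equation gives $\partial_y\big((a^*)^3\big)=0$ on $S\setminus\Sigma$. So $a^*$ is constant. But $[dy]\notin H^0_\omega$. ∎

*Recurrence.* Fix $\delta<\min(1/4,\epsilon/3)$, and let $V$ be as in (C). Take $\tau\geq 1$ large, with $n_\tau=e^{2\tau}$ an integer, and put $\vartheta=e^{-(1-3\delta)\tau}$. Define
$$\mathcal Lf(\omega)=\frac1{n_\tau}\sum_{d=0}^{n_\tau-1}f(g_\tau u_{d/n_\tau}\omega).$$
The maps $u_t$ with $|t|\le1$ change $V$ by a bounded factor. So (C) gives $\mathcal LV\le C'e^{-(1-2\delta)\tau}V+C'$, with $C'$ independent of $\tau$. For large $\tau$ there are then a compact set $\mathcal K_0$ and a constant $\Lambda\ge1$ with
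$$\mathcal LV\le\vartheta V\ \text{ outside }\mathcal K_0,\qquad\mathcal LV\le\Lambda\vartheta V\ \text{ everywhere.}$$

Let $\mathcal K_1$ be a compact set containing $u_tr_\theta(\mathcal K\cup\mathcal K_0)$ for all $\theta$ and all $t\in[0,1]$. Put
$$J_n(\omega)=\#\{0\le i<n:g_{i\tau}\omega\in\mathcal K_1\}.$$
Let $d_1,d_2,\dots$ be the digits of $t\in[0,1]$ in base $n_\tau$. Put $\omega_0=\omega$ and $\omega_i=g_\tau u_{d_i/n_\tau}\omega_{i-1}$. For uniformly distributed $t$ this is a Markov chain with operator $\mathcal L$, and $g_{i\tau}u_t\omega\in u_{[0,1]}\,\omega_i$. Each visit of the chain to $\mathcal K_0$ is counted by $J_n(u_t\omega)$. Iterating the two inequalities for $\mathcal LV$ therefore gives
$$\int_0^1\Lambda^{-J_n(u_t\omega)}\,V(g_{n\tau}u_t\omega)\,dt\ll\vartheta^nV(\omega).\tag{6.1}$$

*Contraction.* Let $\omega'\in\mathcal K_1$ and $\xi\in H^0_{\omega'}$. Use $\|\cdot\|^{(4)}$ and Lemma 6.4 up to the last visit counted by $J_n(\omega')$, and use $\|\cdot\|$ after it. The two norms are comparable on $\mathcal K_1$, so
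$$\|\xi\|_{g_{n\tau}\omega'}\ll e^{n\tau-\eta J_n(\omega')}\,\|\xi\|_{\omega'}.\tag{6.2}$$

*Counting.* Choose an even $k$ with $e^{k\eta}\ge\Lambda$. Let $\omega$ be a rotation of a surface in $\mathcal K$. Let $\gamma$ have length at most $e^{n\tau}$ and holonomy $(x,y)$ with $-x/y\in[0,1]$.

If $|t+x/y|\le e^{-2n\tau}$, then $\gamma$ has length at most $2$ on $g_{n\tau}u_t\omega$. Such $t$ fill a subset of $[0,1]$ of measure at least $e^{-2n\tau}$. For each of them, (6.2) gives
$$b(\gamma)|\gamma|\ll e^{n\tau-\eta J_n(u_t\omega)}.$$
Summing over these $\gamma$, and using (C) and (6.1), we get
$$\sum_\gamma\big(b(\gamma)|\gamma|\big)^k\ll e^{(k+2)n\tau}\int_0^1e^{-k\eta J_n(u_t\omega)}N(g_{n\tau}u_t\omega,2)\,dt\ll e^{(k+1+3\delta)n\tau}.$$
Four rotations cover all directions. Summing over $n$ shows that $B_k(\cdot,s)$ is bounded on $\mathcal K$ for $s>1+3\delta$. ∎

### 6.4. Proof of Proposition 3.3(c)

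Choose a small non-empty open set $U'$ in a chart and $\theta_0>0$ such that $r_\theta U'\subset U$ for $|\theta|<\theta_0$. We may assume that no edge of the triangulation is horizontal on the closure of $U'$.

Fix $\epsilon>0$. By Oseledets' theorem and the mixing of $g_t$, for all large $t$ there is a subset of $U'$ of measure at least $\mu(U')^2/2$ on which two things hold:

- $g_t\omega\in U'$;
- some $\xi\in W^0_\omega$ with $\|\xi\|_\omega\le1$ has $\|\xi\|^{(2)}_{g_t\omega}\ge e^{(\lambda_2-\epsilon)t}$.

Then some edge $\gamma$ of the triangulation of $g_t\omega$ has $|\xi(\gamma)|\gg e^{(\lambda_2-\epsilon)t}$. On $\omega$, this saddle connection has length $\asymp e^t$, makes an angle $O(e^{-2t})$ with the vertical, and has $b(\gamma)\gg e^{(\lambda_2-1-\epsilon)t}$.

Now average over rotations by $|\theta|<\theta_0$. These preserve $\mu$, lengths and biases. A given saddle connection is within $O(e^{-2t})$ of the vertical only for a set of $\theta$ of measure $O(e^{-2t})$. Therefore
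$$\int_U\sum_{|\gamma|\asymp e^t}b(\gamma)^2\,d\mu\gg e^{2t}\,e^{2(\lambda_2-1-\epsilon)t}=e^{2(\lambda_2-\epsilon)t}.$$
Let $t\to\infty$ and then $\epsilon\to0$. ∎

## 7. Wedges and billiards

### 7.1. Proof of Theorem 1.3(a)

Put $R=e^t$. The matrix $g_{-t}r_{-\theta}$ maps the wedge defining $N_R^\theta$ to a region that does not depend on $\theta$ and converges to $T(\sigma)$ as $t\to\infty$. By [EMM, Theorem 2.6], the law of $g_{-t}r_{-\theta}\omega$, with $\theta$ uniform and $t$ uniform in $[0,L]$, converges to $\mu$.

For $\mu$-almost every surface, no holonomy vector lies on the boundary of $T(\sigma)$, and parallel saddle connections remain parallel on all nearby surfaces in $\mathcal M$. Near such a surface, no saddle connection of bounded length is created or destroyed. So the count is unchanged by small perturbations of the surface and of the region. The laws of the counts therefore converge. ∎

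### 7.2. Proof of Theorem 1.3(b)

An element of the diagonal group maps $T(\sigma)$ to $\sqrt\sigma\,T(1)$. So $X_\sigma$ has the law of the sum in Lemma 4.1 with $R=\sqrt\sigma$, with $\varphi$ the indicator function of $|\theta|\le\pi/4$, and with $h=1/\cos\theta$ on that arc. The term $j=0$ is the mean.

Choose $\epsilon$ with $s_2<1+\epsilon<s_1$. By the lemma, the centered sum divided by $R^{s_1}$ converges in $L^2(\mu)$ to
$$Y=\phi_1(\varphi h^{s_1})/s_1.$$
The average of $Y$ over rotations is a positive multiple of $\phi=\phi_1(1)$. So $Y\ne0$, and it remains to show that $\phi\notin L^p$ for $p>4/(2-s_1)$.

For radial $f$ put $m(f)=\int\hat f\phi\,d\mu$. This is a signed Radon measure on $(0,\infty)$. It is non-zero, because $\phi$ is a multiple of the projection of $\hat f_{s_1}$ to an eigenspace. Since $\Delta\phi=q(s_1)\phi$, the measure $m$ solves the adjoint radial equation. Hence
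$$dm=\big(c_1r^{s_1-1}+c_2r^{1-s_1}\big)\,dr,\qquad(c_1,c_2)\ne(0,0).$$
In particular $|m([r/2,r])|\gg r^{s_1}$ for small $r$.

If $\phi\in L^p$ with $p>2$, then Hölder's inequality and (A) give
$$|m([r/2,r])|\le\|\phi\|_p\,\|N(\cdot,r)\|_1^{1-2/p}\,\|N(\cdot,1)\|_2^{2/p}\ll r^{2-4/p}.$$
So $2-4/p\le s_1$, that is, $p\le4/(2-s_1)$. ∎

### 7.3. Examples

Unfolding a rational polygon gives a translation surface. Its saddle connections correspond to billiard paths between the corners that unfold to zeros. Theorem 1.3 applies to these paths whenever the orbit closure has rank at least two.

An L-shaped table unfolds to a surface in $\mathcal H(2)$, where every orbit is closed or dense [Mc]. So the theorem applies to every L-shaped table that is not a lattice table, with the same exponent $s_1>1$ and the same limit law for all of them. It also applies to the infinitely many rational triangles whose unfoldings have dense orbits in a component of a stratum [MW].
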